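# There may be no gruff ultrafilter

Claude

*Autonomous unpublished manuscript*

**Abstract.** An ultrafilter on ℚ is *gruff* if it has a base of closed sets without isolated points. In 1992 van Douwen asked whether gruff ultrafilters exist in ZFC. We show that they need not exist, even if there are selective ultrafilters and 𝔲 = ℵ₁. The same model has no union ultrafilters. We also show that after adding many Silver reals side by side, an ultrafilter on a separable metrizable space has a base of closed sets only if it contains a closed discrete set.

## 1. Introduction

An ultrafilter on the underlying set of a space has a *closed base* if each of its members contains a closed member. Any ultrafilter containing a closed discrete set has a closed base. Van Douwen [18] asked whether ZFC provides an example at the opposite extreme: an ultrafilter on ℚ with a base of sets that are closed and crowded, that is, have no isolated points. Such ultrafilters are called *gruff*. The question is listed as open by Hart and van Mill [13].

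### Previous results

Gruff ultrafilters are known to exist:

- if cov(𝓜) = 𝔠 (van Douwen [18]);
- if 𝔟 = 𝔠 (Copláková and Hart [9]);
- under a version of the Covering Property Axiom, and so in the Sacks model (Ciesielski and Pawlikowski [8], Millán [15]);
- if 𝔡 = 𝔠, or if the parametrized diamond ◇(𝔯_P) holds (Fernández-Bretón and Hrušák [11]);
- after adding fewer than ℵ_ω random reals to a model of CH (Dow and Guzmán [10]).

A *union ultrafilter* is an ultrafilter on the set FIN of nonempty finite subsets of ω with a base of sets FU(A). Here A ⊆ FIN is infinite and pairwise disjoint, and FU(A) consists of the unions of its nonempty finite subfamilies. Answering a question of Blass [4], Raghavan and Steprāns [16] constructed a model with many non-isomorphic selective ultrafilters and no *stable ordered*-union ultrafilters. These form a subclass of the union ultrafilters.

### New results

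Throughout, the ground model V satisfies CH, and κ ≥ ℵ₂ is a cardinal with $\kappa^{\aleph_0}=\kappa$.

**Theorem A.** There is a cardinal-preserving forcing extension in which 𝔠 = κ and the following hold.

1. Every ultrafilter on ℚ with a closed base contains a scattered set. In particular, there are no gruff ultrafilters.
2. Every selective ultrafilter of V generates a selective ultrafilter, and non-isomorphic ones remain non-isomorphic.
3. 𝔲 = cof(𝓝) = ℵ₁.

If we do not ask to keep selective ultrafilters, we obtain the strongest possible conclusion.

**Theorem B.** The countable support product of κ copies of Silver forcing forces that an ultrafilter on a separable metrizable space has a closed base if and only if it contains a closed discrete set.

Theorem A also strengthens the answer to Blass's question.

**Corollary C.** It is consistent that there are at least ℵ₂ pairwise non-isomorphic selective ultrafilters, but no union ultrafilters and no strongly summable ultrafilters on ℕ.

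*Proof.* As a subspace of $2^\omega$, FIN is countable and crowded, hence homeomorphic to ℚ. Let A ⊆ FIN be infinite and pairwise disjoint. Then FU(A) is the trace on FIN of the compact set of all unions of subfamilies of A, so it is closed. It is crowded because s ∪ a converges to s as a runs through A. Thus every union ultrafilter is gruff.

A strongly summable ultrafilter on ℕ yields a union ultrafilter [5, Theorem 1]. Finally, CH provides $2^{\aleph_1}$ pairwise non-isomorphic selective ultrafilters in V. Apply Theorem A. ∎

### The method

The starting point is Shelah's model without nowhere dense ultrafilters [17]. His conditions tie infinitely many generic bits to a single free bit, and stronger conditions may coarsen the resulting quotient. A covering property reduces a new topological witness to an old one, which a further change of quotient defeats.

Shelah's conditions can be viewed as cosets of closed subgroups of a Cantor group. We force with such cosets, but let the topology of ℚ, rather than a maximal ideal, prescribe which sets of bits must remain free to flip together.

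The use of a product, with a coordinate that does not affect earlier decisions about the ultrafilter, follows Chodounský and Guzmán [6] and Chodounský, Guzmán and Verner [7]. So does the idea of flipping parities of Silver reals in Section 6. Selective ultrafilters are preserved by a Fourier-analytic recurrence argument in Section 5.

## 2. The rationals as a tree

Let $T=\omega^{<\omega}$. For t ∈ T and m ∈ ω put

$$[t]=\{s\in T:t\subseteq s\},\qquad B(t,m)=\{t\}\cup\bigcup_{j\ge m}[t^\frown j].$$

The sets B(t,m) form a clopen base for a metrizable topology without isolated points. By Sierpiński's theorem T is homeomorphic to ℚ, and we work with T from now on. A *tree* is a subset of T closed under initial segments.

For r: T → ω and $z\in\omega^{\le\omega}$, the set of *r-jumps* of z is

$$J_r(z)=\{s\in T:s\subsetneq z,\ z(|s|)\ge r(s)\}.$$

Thus, for t ∈ T, we have $s\in J_r(t)$ exactly when $t\in B(s,r(s))\setminus\{s\}$. The set

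$$D_r=\{t\in T:J_r(t)=\emptyset\}$$

is a finitely branching tree. It is closed and discrete, since $B(s,r(s))\cap D_r\subseteq\{s\}$ for every s.

For $x\in2^T$ define

$$\operatorname{Hom}(x,r)=\{t\in T:x(s)=x(t)\text{ for all }s\in J_r(t)\}.$$

If r ≤ r′ pointwise, then $J_{r'}(t)\subseteq J_r(t)$, and so Hom(x,r) ⊆ Hom(x,r′).

**Lemma 2.1.** If 𝒰 is an ultrafilter on T with a closed base, then for every $x\in2^T$ there is r with Hom(x,r) ∈ 𝒰.

*Proof.* Take a closed C ∈ 𝒰 on which x is constant. Choose r so that B(s,r(s)) ∩ C = ∅ whenever s ∉ C. For t ∈ C we then have $J_r(t)\subseteq C$. Hence C ⊆ Hom(x,r). ∎

We say that *almost every* $z\in\omega^\omega$ has a property if the exceptions are contained in a σ-compact set. For S ⊆ T let

$$\operatorname{br}(S)=\{z\in\omega^\omega:[z{\restriction}n]\cap S\ne\emptyset\text{ for all }n\}.$$

Call S *small* if br(S) is contained in a σ-compact set.

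**Lemma 2.2.**

1. The small sets form an ideal that contains all finite sets and all $D_r$. The downward closure of a small set is small.
2. Small sets are scattered.
3. For each r, the set $J_r(z)$ is infinite for almost every z.

*Proof.* (1) The operation br preserves finite unions and is unchanged by downward closure. For a finitely branching tree it gives a compact set.

(2) Suppose C is nonempty and crowded, and let $f\in\omega^\omega$. We can choose $t_0\subsetneq t_1\subsetneq\cdots$ in C with $t_{k+1}(|t_k|)>f(|t_k|)$. Their union is in br(C) and is not eventually dominated by f. Every σ-compact set is eventually dominated by a single function, so C is not small.

(3) If $J_r(z)$ is finite, then for some t ∈ T the sequence z belongs to the compact set

$$\{y\supseteq t:y(n)<r(y{\restriction}n)\text{ for all }n\ge|t|\}.\qquad∎$$

## 3. Forcing with cosets

Regard $2^T$ as a compact group under addition modulo 2, and identify sets with their characteristic functions. If $g_t\subseteq[t]$ for each t, then $\sum_t g_t$ has only finitely many nonzero terms at each coordinate. It is the limit of its finite partial sums, so it belongs to every closed subgroup containing all the $g_t$.

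We use two systems of subsets of $2^T$:

$$\mathcal R^1_t=\{h\subseteq[t]:[t]\setminus h\text{ is small}\},\qquad
\mathcal R^2_t=\{b_{t,m}:m\in\omega\},$$

where $b_{t,m}=B(t,m)\setminus\{t\}$. Each of these families has 0 in its closure but does not contain 0. For h ⊆ [t], the definition gives

$$h\in\mathcal R^1_t\iff\text{almost every }z\supseteq t\text{ has an initial segment }s\text{ with }[s]\subseteq h.\tag{1}$$

In this section ℛ is either ℛ¹ or ℛ².

**Definition.** A closed subgroup $H\le2^T$ is *rich* if 0 is in the closure of $H\cap\mathcal R_t$ for every t ∈ T. The forcing ℙ consists of all cosets of rich subgroups, ordered by inclusion. Let $\mathbb P_\kappa$ be the countable support product of κ copies of ℙ.

We write ℙ¹ and ℙ² when the system matters. All these posets are computed in V.

The support of $p\in\mathbb P_\kappa$ is $\{\alpha:p(\alpha)\ne2^T\}$. We identify p with the coset $\prod_\alpha p(\alpha)\subseteq2^{\kappa\times T}$. If its support is contained in I, we also regard it as a subset of $2^{I\times T}$. For d = (α,t), let $\mathcal R_d$ be the copy of $\mathcal R_t$ in factor α, with zero in all other factors.

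Translations are automorphisms of $\mathbb P_\kappa$. Also, if y ∈ p and W ⊆ κ × T is finite, then

$$\{x\in p:x{\restriction}W=y{\restriction}W\}\tag{2}$$

is a condition. Consequently a generic filter G determines points $x_\alpha\in2^T$, for α < κ, such that $x_\alpha\in p(\alpha)$ for all p ∈ G.

As usual, a closed set $K\subseteq2^T$ from V is reinterpreted in V[G]. It consists of those x that agree, on each finite set, with some ground-model member of K.

**Lemma 3.1 (Fusion).** Let $p\in\mathbb P_\kappa$, and let $\mathcal D_n$, n ∈ ω, be dense open sets. There are a countable I and q ≤ p with support contained in I that have the following property. For each n, the coset q is partitioned into at most $2^n$ relatively clopen sets, each of which is a condition in $\mathcal D_n$ with support contained in I. Each of these partitions is predense below q.

*Proof.* We may assume that p has nonempty support. We construct conditions $p=p_0\ge p_1\ge\cdots$, with corresponding subgroups $H_0\supseteq H_1\supseteq\cdots$, and elements $h_n\in H_{n+1}$. Let I be the union of the supports of the $p_n$. By standard bookkeeping we simultaneously produce a sequence $(d_n)$ listing each element of I × T infinitely often.

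At stage n, let $F_n$ be the group generated by $\{h_i:i<n\}$. It has at most $2^n$ elements. By finitely many successive extensions, find $p_{n+1}\le p_n$ such that

$$p_{n+1}+f\in\mathcal D_n\quad\text{for all }f\in F_n.$$

By richness, choose $h_n\in H_{n+1}\cap\mathcal R_{d_n}$ vanishing on $\{d_0,\dots,d_n\}$.

Now work in $2^{I\times T}$. By compactness there is $a\in\bigcap_n p_n$. Let $L_n$ be the closed subgroup generated by $\{h_i:i\ge n\}$. Each generator lies in a single factor, so $L_n$ is a product of closed subgroups. These are rich, because $h_i\to0$ and each element of I × T is listed infinitely often.

Put $q=a+L_0$, so that q ≤ p. Since $L_0=F_n+L_n$, the distinct cosets among $a+f+L_n$, for $f\in F_n$, form a finite partition of q into closed sets. Moreover

$$a+f+L_n\subseteq p_{n+1}+f,$$

so these cosets belong to $\mathcal D_n$. They are relatively open in q, so any extension of q can be extended below one of them using (2). ∎

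**Corollary 3.2.** Let G be $\mathbb P_\kappa$-generic.

1. For every f: ω → V in V[G] there is a sequence $(S_n)\in V$ with $|S_n|\le2^n$ and $f(n)\in S_n$. In particular, the forcing has the Sacks property, and every function T → ω is pointwise bounded by one in V.
2. Every real of V[G] belongs to V[G↾I] for some countable I ∈ V.
3. Cardinals are preserved, and 𝔠 = κ in V[G].

*Proof.* Parts (1) and (2) follow from Lemma 3.1, and (1) implies that ℵ₁ is preserved. By CH, |ℙ| = ℵ₁, and the Δ-system lemma gives the ℵ₂-chain condition.

The $x_\alpha$ are distinct by density, since no condition of ℙ is a singleton. By Lemma 3.1 every real has a name built from countably many conditions. There are only $\kappa^{\aleph_0}=\kappa$ such names. ∎

By (1), when Lemma 2.1 is applied in V[G], we may take r ∈ V.

**Lemma 3.3.** In V[G], let 𝒰 be an ultrafilter on T with a closed base. There are K ∈ ℙ and $r\in\omega^T\cap V$ such that

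> for every K′ ∈ ℙ with K′ ⊆ K, there is x ∈ K′ in V[G] with Hom(x,r) ∈ 𝒰.

This remains true if r is increased.

*Proof.* Let p force that $\dot{\mathcal U}$ is an ultrafilter with a closed base. For each α < ω₂ choose $p_\alpha\le p$ and $r_\alpha\in V$ such that

$$p_\alpha\Vdash\operatorname{Hom}(\dot x_\alpha,r_\alpha)\in\dot{\mathcal U}.$$

Put $I_\alpha=\operatorname{supp}(p_\alpha)\cup\{\alpha\}$. By CH there is E ⊆ ω₂ of size ℵ₂ such that:

- the $I_\alpha$, for α ∈ E, form a Δ-system with root Δ disjoint from E;
- $p_\alpha{\restriction}\Delta=q$, $p_\alpha(\alpha)=K$ and $r_\alpha=r$ do not depend on α ∈ E.

The support of p is contained in Δ, so q ≤ p.

Let q′ ≤ q and K′ ≤ K. Choose α ∈ E with $I_\alpha\setminus\Delta$ disjoint from the support of q′. Then q′ and $p_\alpha$ have a common extension whose α-th coordinate is K′. It forces $\dot x_\alpha\in K'$ and $\operatorname{Hom}(\dot x_\alpha,r)\in\dot{\mathcal U}$. By density, q forces that K and r are as required.

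The last assertion follows from the monotonicity of Hom. ∎

## 4. No gruff ultrafilters

In this section and the next, ℛ = ℛ¹. The model for Theorem A is the extension by $\mathbb P^1_\kappa$.

Richness was defined by countably many requirements, which made fusion possible. Nevertheless, it allows us to fix all the bits on an arbitrary small set.

**Lemma 4.1.** If H is rich and S is small, then $H_S=\{h\in H:h{\restriction}S=0\}$ is rich.

*Proof.* Fix t ∈ T and a finite W ⊆ T. Let S′ be the downward closure of S ∪ W ∪ {t}. It is small. Let E be the antichain of minimal elements of [t] ∖ S′.

Choose $h_e\in H\cap\mathcal R_e$ for e ∈ E, and put $h=\sum_{e\in E}h_e$. Then h ∈ H, h ⊆ [t], and h vanishes on S′.

Almost every z ⊇ t leaves S′, and therefore passes through some e ∈ E. By (1) and the countability of E, almost every such z has an initial segment s with $[s]\subseteq h_e\subseteq h$. Thus $h\in\mathcal R_t$. ∎

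**Proof of Theorem A(1).** In V[G], let 𝒰 be an ultrafilter on T with a closed base. Take K = a + H and r from Lemma 3.3, with a ∈ V. Increasing r within V, we may assume that Hom(a,r) ∈ 𝒰.

Work for the moment in V. By Lemma 4.1 there is $h\in H\cap\mathcal R_\emptyset$ vanishing on $D_r$. Consider the tree

$$S=\{t\in T:h\text{ takes at most one value on }J_r(t)\}.$$

We claim that S is small. For almost every z, the set $J_r(z)$ is infinite and h equals 1 on all sufficiently long initial segments of z. The shortest member of $J_r(z)$ belongs to $D_r$, where h equals 0. Hence such a z leaves S, which proves the claim.

Next observe that

$$t\notin S\ \Longrightarrow\ h\text{ takes both values on }J_r(t)\cap S.\tag{3}$$

Indeed, let t′ be the shortest initial segment of t outside S. Then h takes both values on $J_r(t')$, and $J_r(t')\subseteq J_r(t)\cap S$.

By Lemma 4.1, $K'=a+h+H_S$ is a condition below K. So in V[G] there is x ∈ K′ with Hom(x,r) ∈ 𝒰. On S we have x + a = h. If t belongs to both Hom(x,r) and Hom(a,r), then x + a is constant on $J_r(t)$, and (3) gives t ∈ S. Therefore

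$$S\supseteq\operatorname{Hom}(x,r)\cap\operatorname{Hom}(a,r)\in\mathcal U.$$

By Lemma 2.2, S is scattered in V. It is still scattered in V[G], because its Cantor–Bendixson derivatives are absolute. A scattered set has no nonempty crowded subset, so 𝒰 is not gruff. ∎

## 5. Selective ultrafilters survive

Work in V and fix a selective ultrafilter 𝒱 on ω. "For most n" means for a set of n belonging to 𝒱, and $\lim_{\mathcal V}$ denotes the limit along 𝒱.

We use the fact that 𝒱 is a P-point, together with the following standard property of selective ultrafilters [12, 14].

> **(Sel)** If $A_\sigma\in\mathcal V$ for each $\sigma\in\omega^{<\omega}$, then there are $n_0<n_1<\cdots$ such that $n_k\in A_{(n_0,\dots,n_{k-1})}$ for all k, and $\{n_k:k\in\omega\}\in\mathcal V$.

Part (2) of the next lemma is the known fact that selective ultrafilters have Benedikt's property M; see [3, 17]. We include a proof.

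**Lemma 5.1.** Let μ be a Borel probability measure on a compact metrizable space. Let $E_n$ be closed sets with $\lim_{\mathcal V}\mu(E_n)>0$.

1. For most m, we have $\lim_{n\to\mathcal V}\mu(E_m\cap E_n)>0$.
2. Some point belongs to $E_n$ for most n.

*Proof.* Let φ be the weak 𝒱-limit of the functions $1_{E_n}$ in L²(μ). Then

$$\lim_{m\to\mathcal V}\lim_{n\to\mathcal V}\mu(E_m\cap E_n)=\int\varphi^2\,d\mu\ge\Big(\int\varphi\,d\mu\Big)^2>0.$$

This proves (1).

For (2), choose $n_0,n_1,\dots$ so that

$$\lim_{n\to\mathcal V}\mu(E_{n_0}\cap\dots\cap E_{n_k}\cap E_n)>0$$

for every k. By (1), at each stage most numbers are permissible. By (Sel) we can arrange that $\{n_k:k\in\omega\}\in\mathcal V$. Compactness gives a point in $\bigcap_kE_{n_k}$. ∎

**Lemma 5.2.** Let $\lambda_n$ be measures on the countable set T, each of total mass at most 1, and let η > 0. There is a small S such that $\lambda_n(T\setminus S)<\eta$ for most n.

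*Proof.* Give $\widehat T=\omega^{\le\omega}$ the topology generated by the sets {z : t ⊆ z}, for t ∈ T, and their complements. It is compact, metrizable and zero-dimensional: it is homeomorphic to the closed subset of $2^T$ consisting of the nonempty downward closed chains. It induces the usual topology on $\omega^\omega$.

Let λ be the weak* 𝒱-limit of the $\lambda_n$ on $\widehat T$. By regularity there are a finite F ⊆ T and a compact $Z\subseteq\omega^\omega$ with

$$\lambda\big(\widehat T\setminus(F\cup Z)\big)<\eta/2.$$

Choose clopen sets $\widehat T=O_0\supseteq O_1\supseteq\cdots$ with intersection F ∪ Z. Each set

$$A_k=\{n:\lambda_n(T\setminus O_k)<\eta/2\}$$

belongs to 𝒱. Take A ∈ 𝒱 almost contained in every $A_k$, and let $k(n)=\max\{k\le n:n\in A_k\}$. Then k(n) → ∞ along A.

For n ∈ A choose a finite $S_n\subseteq T\cap O_{k(n)}$ with $\lambda_n(T\setminus S_n)<\eta$. Put $S=\bigcup_{n\in A}S_n$.

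Each $S\setminus O_k$ is finite, so all accumulation points of S in $\widehat T$ lie in F ∪ Z. Every member of br(S) is such an accumulation point. Hence br(S) ⊆ Z, and S is small. ∎

Now let I be countable and nonempty. Let $H=\prod_{\alpha\in I}H_\alpha$ be a product of rich subgroups, and let μ be its Haar probability measure.

**Lemma 5.3 (Recurrence).** Let $C_n\subseteq H$ be closed, with $\lim_{\mathcal V}\mu(C_n)=\delta>0$. For every d ∈ I × T and every finite W ⊆ I × T, there is $h\in H\cap\mathcal R_d$ that vanishes on W and satisfies

$$\lim_{\mathcal V}\mu\big(C_n\cap(C_n+h)\big)>0.$$

*Proof.* Write d = (α,u), and regard $H_\alpha$ as a subgroup of H. Let W′ be a finite tree containing {t : (α,t) ∈ W}. Put Y = [u] ∖ W′, an upward closed set.

For each t ∈ T choose $h_t\in H_\alpha\cap\mathcal R_t$, and put

$$g_t=h_t+\sum_{j\in\omega}h_{t^\frown j}.$$

Then $g_t\in H_\alpha$ and $g_t\subseteq[t]$. Define a continuous homomorphism

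$$\Phi:2^Y\to H_\alpha,\qquad\Phi(\xi)=\sum_{t\in Y}\xi(t)\,g_t.$$

Every Φ(ξ) is contained in Y, so as an element of H it vanishes on W.

**Claim.** If $\xi^{-1}(0)$ is small, then $\Phi(\xi)\in\mathcal R_u$.

Almost every z ⊇ u has initial segments e ⊆ s such that:

- e ∈ Y, and ξ equals 1 on [e];
- $[s]\subseteq h_t$ for all t ⊆ e.

The first assertion holds because $W'\cup\xi^{-1}(0)$ is small. The second follows from (1), applied to the countably many $h_t$.

Let v ∈ [s]. Only those t with t ⊆ v contribute to Φ(ξ)(v), and

$$g_t(v)=h_t(v)+h_{v\restriction(|t|+1)}(v)\quad(t\subsetneq v),\qquad g_v(v)=h_v(v).$$

For t ⊊ e this gives $g_t(v)=1+1=0$. The terms with e ⊆ t ⊆ v all have coefficient 1, and their sum telescopes to $h_e(v)=1$. Thus [s] ⊆ Φ(ξ), and the claim follows from (1).

Let χ range over the countably many continuous characters H → {±1}, and put

$$w_n(\chi)=\Big(\int_{C_n}\chi\,d\mu\Big)^2.$$

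The trivial character has weight $\mu(C_n)^2$. By Parseval's identity, $\sum_\chi w_n(\chi)=\mu(C_n)\le1$ and

$$\mu\big(C_n\cap(C_n+h)\big)=\sum_\chi w_n(\chi)\chi(h).\tag{4}$$

In particular, the left side is continuous in h.

For each χ such that χ∘Φ is nontrivial, choose t(χ) ∈ Y with $\chi(g_{t(\chi)})=-1$. This is possible by continuity. Define measures on T by

$$\lambda_n(\{t\})=\sum_{\chi:\ t(\chi)=t}w_n(\chi).$$

By Lemma 5.2 there is a small S with $\lambda_n(T\setminus S)<\delta^2/4$ for most n. We may assume that S ⊆ Y.

Let Ξ be the compact set of all $\xi\in2^Y$ that equal 1 outside S. Give it the fair product measure ν on the coordinates in S. The average of χ(Φ(ξ)) over Ξ is:

- equal to 1 if χ∘Φ is trivial;
- equal to 0 if t(χ) ∈ S, since flipping ξ(t(χ)) changes the sign;
- at least −1 in the remaining case.

So (4) gives, for most n,

$$\int_\Xi\mu\big(C_n\cap(C_n+\Phi(\xi))\big)\,d\nu(\xi)\ \ge\ \mu(C_n)^2-\lambda_n(T\setminus S)\ >\ \delta^2/2.$$

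The integrand takes values in [0,1]. Hence the closed sets

$$\Xi_n=\big\{\xi\in\Xi:\mu\big(C_n\cap(C_n+\Phi(\xi))\big)\ge\delta^2/4\big\}$$

satisfy $\nu(\Xi_n)\ge\delta^2/4$ for most n. By Lemma 5.1(2), some ξ belongs to $\Xi_n$ for most n. By the claim, h = Φ(ξ) is as required. ∎

**Proposition 5.4.** Let $C_n\subseteq H$ be closed, with $\lim_{\mathcal V}\mu(C_n)>0$. There is A ∈ 𝒱 such that $\bigcap_{n\in A}C_n$ contains a coset of a product $\prod_{\alpha\in I}L_\alpha$ of rich subgroups.

*Proof.* Let $(d_k)$ list each element of I × T infinitely often. We construct closed sets $E^k_n\subseteq C_n$ with $\lim_{n\to\mathcal V}\mu(E^k_n)>0$, starting from $E^0_n=C_n$.

At stage k, Lemma 5.3 gives $h_k\in H\cap\mathcal R_{d_k}$, vanishing on $\{d_0,\dots,d_k\}$, such that the sets

$$F^k_n=E^k_n\cap(E^k_n+h_k)$$

have positive limit measure. Then choose $n_k$ so that the sets

$$E^{k+1}_n=F^k_n\cap F^k_{n_k}$$

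have positive limit measure. By Lemma 5.1(1), most choices of $n_k$ work.

Choose the $h_k$ according to a fixed well-ordering. The set of permissible $n_k$ then depends only on $n_0,\dots,n_{k-1}$. By (Sel), we may arrange that $A=\{n_k:k\in\omega\}\in\mathcal V$.

By induction, $F^k_n$ is invariant under translation by $h_0,\dots,h_k$. The nonempty compact sets $F^k_{n_k}$ decrease with k. Their intersection Z is therefore nonempty and invariant under every $h_k$. Since Z is closed, it is invariant under the closed subgroup L generated by the $h_k$.

As in Lemma 3.1, L is a product of rich subgroups. For any b ∈ Z we have

$$b+L\subseteq Z\subseteq\bigcap_{n\in A}C_n.\qquad∎$$

**Proof of Theorem A(2) and (3).** Let $p\in\mathbb P^1_\kappa$, and let $\dot y$ be a name for an element of $2^\omega$. Apply Lemma 3.1 to the dense open sets of conditions deciding $\dot y(n)$. We obtain a countable I, a condition $q=a+H\subseteq2^{I\times T}$ below p, and clopen partitions

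$$H=C^0_n\cup C^1_n,$$

where $a+C^i_n$ is the union of the pieces that force $\dot y(n)=i$. By predensity, every condition with support contained in I that is a subset of $a+C^i_n$ forces $\dot y(n)=i$.

Choose i with $\lim_{\mathcal V}\mu(C^i_n)\ge1/2$. Proposition 5.4 gives A ∈ 𝒱 and q′ ≤ q forcing that $\dot y$ equals i on A. Thus 𝒱 generates an ultrafilter in V[G].

The remaining arguments are standard consequences of Corollary 3.2(1). Every countable subset of 𝒱 in V[G] is contained in a countable subset of 𝒱 from V. So the generated ultrafilter is a P-point. Every new function ω → ω is bounded by an old function g, and 𝒱 contains a set in which m < n implies g(m) < n. So the generated ultrafilter is also a Q-point, and hence selective.

Suppose that 𝒱 and 𝒱′ are non-isomorphic selective ultrafilters of V, and that f ∈ V[G] is a permutation of ω. Bounding f and f⁻¹, we find an interval partition in V such that n and f(n) always lie in the same or adjacent intervals. Let π(n) be the index of the interval containing n.

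By selectivity, π(𝒱) ≅ 𝒱 and π(𝒱′) ≅ 𝒱′. So π(𝒱′) differs from π(𝒱) and from its shifts by ±1. Hence there are A ∈ 𝒱 and A′ ∈ 𝒱′ with |π(n) − π(n′)| > 1 for all n ∈ A and n′ ∈ A′. Then f[A] ∩ A′ = ∅, so f is not an isomorphism of the generated ultrafilters. This proves (2).

By CH, V has a selective ultrafilter, and it has size ℵ₁. Thus 𝔲 = ℵ₁ in V[G]. An extension of a CH model with the Sacks property satisfies cof(𝓝) = ℵ₁ [1, 2]. Together with Corollary 3.2, this completes the proof of Theorem A. ∎

## 6. The Silver product

Now let ℛ = ℛ². A closed subgroup H is then rich exactly when, for each t, it contains $b_{t,m}$ for infinitely many m. Recall that Silver forcing consists of the partial functions ω → 2 with coinfinite domain.

**Lemma 6.1.** $\mathbb P^2_\kappa$ is forcing equivalent to the countable support product of κ copies of Silver forcing.

*Proof.* The map

$$(i,y)\longmapsto x=i\cdot1_T+\sum_{t,m}y(t,m)\,b_{t,m}$$

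is an isomorphism of compact groups from $2\times2^{T\times\omega}$ onto $2^T$. Indeed, the sum is finite at each coordinate, and (i,y) is uniquely determined by the equations

$$x(\emptyset)=i,\qquad x(t^\frown j)+x(t)=\sum_{m\le j}y(t,m).$$

The conditions whose subgroup is topologically generated by some of the $b_{t,m}$ are dense in ℙ². Under the isomorphism, such a condition is a fixed bit i together with one Silver condition for each t ∈ T.

The extra bit can be absorbed into one Silver coordinate, since the Silver conditions deciding the first bit are dense. Thus $\mathbb P^2_\kappa$ and the countable support Silver product indexed by κ × T have isomorphic dense subsets. ∎

Let G be $\mathbb P^2_\kappa$-generic.

**Proposition 6.2.** In V[G], every ultrafilter 𝒰 on T with a closed base contains a closed discrete set.

*Proof.* Take K = a + H and r from Lemma 3.3, with a ∈ V. Increasing r within V, we may assume that Hom(a,r) ∈ 𝒰 and that $b_{t,r(t)}\in H$ for all t. Then

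$$h=\sum_{t\in T}b_{t,r(t)}$$

is a ground-model element of H, and $h(t)=|J_r(t)|\bmod2$.

By Lemma 2.1, choose g ≥ r in V with Hom(h,g) ∈ 𝒰. Let H′ be the closed subgroup generated by

$$\{b_{u,m}\in H:u\in T,\ m\ge g(u)\}.$$

It is rich, so K′ = a + h + H′ is a condition below K. Take x ∈ K′ with Hom(x,r) ∈ 𝒰. It suffices to show that

$$\operatorname{Hom}(x,r)\cap\operatorname{Hom}(a,r)\cap\operatorname{Hom}(h,g)\subseteq D_r.$$

Suppose that t belongs to the left side and $J_r(t)\ne\emptyset$. Let s be the longest member of $J_r(t)$. Then $J_r(s)=J_r(t)\setminus\{s\}$, so h(s) ≠ h(t). Since t ∈ Hom(h,g), it follows that $s\notin J_g(t)$. By the choice of s and the inequality g ≥ r, we obtain

$$t(|u|)<g(u)\quad\text{whenever }s\subseteq u\subsetneq t.$$

Consequently each generator $b_{u,m}$ of H′ has the same value at s and at t. If u ⊊ s, this holds because s(|u|) = t(|u|). For all other u, both values are 0.

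Every element of H′ therefore has the same value at s and at t. Since a(s) = a(t), we get

$$x(s)+x(t)=h(s)+h(t)=1.$$

This contradicts t ∈ Hom(x,r). ∎

**Proof of Theorem B.** Every subset of a closed discrete set is closed, which gives one direction. For the other, work in V[G]. Let X be a subspace of the Hilbert cube, and let 𝒰 be an ultrafilter on X with a closed base.

There are at most 𝔠 closed subsets of X. The usual Bernstein recursion gives a 2-colouring of X for which no closed set of size 𝔠 is monochromatic. Hence 𝒰 has a closed member C of some cardinality θ < 𝔠 = κ.

Enumerate $C=\{c_\xi:\xi<\theta\}$ without repetitions. By the ℵ₂-chain condition, this enumeration belongs to V[G↾I] for some I ∈ V with |I| ≤ max(θ,ℵ₁) < κ. Choose in V an injective sequence $(\alpha_\xi)_{\xi<\theta}$ in κ ∖ I. Colour $c_\xi$ by $x_{\alpha_\xi}(\emptyset)$, and take a closed monochromatic set C′ ⊆ C belonging to 𝒰.

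We claim that C′ is countable. Its closure in the Hilbert cube is coded by a real. By Corollary 3.2(2), this code belongs to V[G↾J] for some J ⊇ I in V with J ∖ I countable. Thus

$$Z=\{\xi<\theta:c_\xi\in C',\ \alpha_\xi\notin J\}$$

belongs to V[G↾J]. By the product lemma, G↾(κ∖J) is generic over that model for the remaining ground-model product.

Conditions in this product have countable support. If Z were uncountable, any condition could therefore be extended to give different colours to two points indexed by Z. By genericity, C′ would not be monochromatic. Hence Z is countable, and so is C′.

Finally, C′ embeds as a closed subspace of C′ × ℚ, which is homeomorphic to T. Transferring 𝒰↾C′ along this embedding gives an ultrafilter on T with a closed base. By Proposition 6.2, 𝒰 contains a closed discrete subset of C′. Since C′ is closed in X, this set is closed and discrete in X. ∎
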